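\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bU}{\overline{U}}
\newcommand{\bD}{\overline{D}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\hpi}{\widehat{\pi}_1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hol}{Hol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
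\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Decomposition of multiplicative symplectic varieties]{A Beauville--Bogomolov decomposition for multiplicative symplectic varieties and character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study affine symplectic varieties which are logarithmic Calabi--Yau with maximal boundary. They include the normalised generic character varieties of punctured surfaces, for every reductive group. We prove a Beauville--Bogomolov decomposition theorem for this class. If the smooth locus is simply connected, the variety is uniquely a product of irreducible factors, on each of which the logarithmic forms are generated by the symplectic form. In general, a quasi-\'etale cover is a product of irreducible factors, a torus, and a variety with a torus-valued moment map whose general reductions are again covered by products of irreducible factors. This gives a geometric counterpart of the canonical decompositions of Crawley-Boevey and of Schedler and Tirelli, in which no quiver is needed.
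\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
This paper concerns the global structure of affine symplectic varieties whose symplectic form has logarithmic poles at infinity. Character varieties are the main examples. Our aim is to identify the pieces from which all such varieties are built. We work over $\C$, and symplectic varieties are understood in the sense of Beauville \cite{Bea00}.

For quiver varieties, the pieces are given by Crawley-Boevey's canonical decomposition \cite{CB}. Schedler and Tirelli \cite{ST} proved a weaker decomposition for multiplicative quiver varieties and used it to study their symplectic resolutions. They asked for a refinement of it, and for an extension of their results to character varieties of arbitrary groups \cite[\S7]{ST}. For $\GL_n$, much more is now known through the solution of the Deligne--Simpson problem \cite{CBH,Shu}. All of these results are formulated through the root system of a quiver, and no such root system is available for other groups.

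For compact varieties there is a decomposition of a different nature. By the theorem of Beauville and Bogomolov \cite{Bea83}, a compact K\"ahler manifold with a holomorphic symplectic form is covered by a product of a torus and irreducible symplectic manifolds. This was extended to projective klt varieties by Druel, Greb--Guenancia--Kebekus and H\"oring--Peternell \cite{Dru,GGK,HP}. For conical symplectic singularities, an analogue asked for by Namikawa is obtained in \cite{Oda}. These results use Ricci-flat metrics, which force the tangent sheaf to be polystable. For log canonical pairs, polystability and the expected decomposition both fail in general \cite{BFPT,CG}. We show that a decomposition theorem nevertheless holds in the affine symplectic case, and that the failure of polystability there is caused by torus actions.

\subsection{Summary of results}

\begin{defn}\label{d:mult}
An affine symplectic variety $(U,\omega)$ of dimension $2n$ is \emph{of multiplicative type} if it has a normal projective compactification $\bU$, with reduced boundary $\bD$, such that:
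\begin{itemize}
\item[(a)] $\bD$ is the support of an effective ample Cartier divisor $H$;
\item[(b)] $\omega$ has logarithmic poles at the generic points of $\bD$, we have $\divi(\omega^n)=-\bD$, and $(\bU,\bD)$ is log canonical;
\item[(c)] the boundary is maximal: on a log resolution, $2n$ polar components of $\omega^n$ have a common point.
\end{itemize}
\end{defn}

The space of logarithmic forms on $U$ does not depend on $\bU$; see Section \ref{ss:log}. A \emph{quasi-\'etale cover} is a finite surjection of normal irreducible varieties which is \'etale in codimension one. We write $\hpi$ for the algebraic fundamental group. We call $U$ \emph{irreducible symplectic} if $\hpi(U_\reg)=1$ and its logarithmic two-forms are the multiples of $\omega$, with $n\geq1$.

\begin{thm}\label{t:sc}
Let $U$ be of multiplicative type, with $\hpi(U_\reg)=1$.
\begin{itemize}
\item[(i)] There is a symplectic isomorphism $U\cong U_1\times\cdots\times U_s$, with each $(U_i,\omega_i)$ irreducible symplectic of multiplicative type. The decomposition is unique up to the order of the factors.
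\item[(ii)] The algebra of logarithmic forms on $U_i$ is generated by $\omega_i$.
\end{itemize}
\end{thm}

Part (ii) comes from a stronger statement: on a suitable compactification of $U_i$, the logarithmic tangent sheaf is stable, and its algebraic holonomy group is the full symplectic group. Without a hypothesis on the fundamental group, our main result is the following.

\begin{thm}\label{t:main}
Every variety $(U,\omega)$ of multiplicative type has a quasi-\'etale cover
\[
(\C^\times)^{2m}\times U_0\times U_1\times\cdots\times U_s\longrightarrow U,
\]
whose factors are of multiplicative type and have the following properties.
\begin{itemize}
\item[(i)] $U_1,\dots,U_s$ are irreducible symplectic.
\item[(ii)] Either $U_0$ is a point, or it has a faithful action of a torus $T$ of dimension $a\geq1$, with an invariant dominant moment map $\mu:U_0\to(\C^\times)^a$. For general $t$, the torus acts on $\mu^{-1}(t)$ with finite stabilisers. Each component of $\mu^{-1}(t)/T$ is of multiplicative type, and has a quasi-\'etale cover which is a product of irreducible symplectic varieties.
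\item[(iii)] The pullback of $\omega$ is the sum of the symplectic forms of the factors, plus a linear combination of forms $d\log u\wedge d\log u'$, where $u,u'$ are units.
\end{itemize}
\end{thm}

Here, to say that $\mu$ is a moment map means that contraction with the symplectic form identifies $\operatorname{Lie}T$ with the span of the forms $d\log\mu_j$.

\begin{rem}
The factor $U_0$ has no analogue in the compact case, and it cannot be omitted. The simplest example is the surface $\{xy=1+z,\ z\neq0\}$, with $\mu=z$. The proof shows that $U_0$ can be chosen so that every stable subsheaf of degree zero of its logarithmic tangent sheaf, on the compactification of Lemma \ref{l:model}, is generated by an element of $\operatorname{Lie}T$.
\end{rem}

When there is a simply connected symplectic resolution, the variety itself decomposes, as it does in \cite{CB}.

\begin{coro}\label{c:res}
Let $U$ be of multiplicative type, with a simply connected projective symplectic resolution. Then $U$ is a product of varieties of multiplicative type, on each of which the logarithmic forms are generated by the symplectic form.
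\end{coro}

\subsection{Character varieties}
Let $G$ be a connected reductive group. Consider the variety of $G$-local systems on a surface with $k\geq1$ punctures, with monodromies in the closures of conjugacy classes $\mathcal{C}_1,\dots,\mathcal{C}_k$. Following Su \cite{Su}, we call the classes \emph{generic} if $x_1\cdots x_k\notin[P,P]$ whenever $P$ is a proper parabolic subgroup and each $x_i\in P$ is the semisimple part of an element of $\mathcal{C}_i$. Su constructs compactifications satisfying (a) and (b), and we verify (c) in Section \ref{ss:char}.

\begin{coro}\label{c:char}
For every $G$, every genus and all generic classes, each component of the normalised character variety is of multiplicative type. Hence Theorem \ref{t:main} applies to it.
\end{coro}

\subsection{Outline of the paper}
In Section \ref{s:prelim} we collect the basic properties of varieties of multiplicative type. In Section \ref{s:tangent} we determine the algebraic holonomy groups, in the sense of Balaji and Koll\'ar \cite{BK}, of the stable subsheaves of the logarithmic tangent sheaf. The role of the metric is played by a zero-dimensional stratum of the boundary. Brackets of logarithmic vector fields vanish at such a point, whereas a nonzero global tensor cannot. Once the holonomy is known, we follow the method of \cite{Dru,HP} to show that these subsheaves have algebraic leaves.

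In Section \ref{s:leaves} we study the units on the leaves, and deduce that a stable subsheaf is either trivial or a direct summand. This replaces polystability. In Section \ref{s:decomp} we pass from direct summands to products and prove the results above. Section \ref{s:fut} contains some open questions.

\section{Varieties of multiplicative type}\label{s:prelim}

In this section we recall some facts on logarithmic forms, and discuss fundamental groups, torus actions and compactifications. From now on, $U,\bU,\bD,H$ are as in Definition \ref{d:mult}, $R=\OO(U)$ and $K=\C(U)$. Tensor operations on sheaves are always followed by the double dual.

\subsection{Logarithmic forms}\label{ss:log}
Let $(F,\Delta)$ be a projective log canonical pair, with $\Delta$ reduced and $F\setminus\Delta$ klt. A \emph{logarithmic form} is a section of the reflexive sheaf $\Omega_F^{[p]}(\log\Delta)$. By \cite[Theorem 1.5]{GKKP}, its pullback to a log resolution has logarithmic poles along the preimage of $\Delta$ and no other poles. Thus these are the logarithmic forms of Deligne \cite{Del} on a resolution of $F\setminus\Delta$. They are closed, they do not depend on the compactification, and they are identified with the step $F^pH^p$ of the Hodge filtration.

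Condition (c) says that $\omega^n$ has a nonzero $2n$-fold residue. Equivalently, the class of $\omega^n$ on one, or any, smooth dense open subset does not lie in the step $W_{4n-1}$ of the weight filtration. A quasi-\'etale cover of $U$ is again of multiplicative type: we take the normalisation of $\bU$ in its function field, with the reduced preimage of $\bD$.

The following criterion will produce the other compactifications that we need. A version for Poisson compactifications is used in \cite{Su}.

\begin{lem}\label{l:crit}
Let $F_0$ be a geometrically integral projective variety of dimension $r$ over a field $k$ of characteristic zero, and let $H$ be an effective ample Cartier divisor on it. Let $F$ be its normalisation and $\Delta\subset F$ the reduced preimage of $H$. Suppose we are given:
\begin{itemize}
\item a nonzero alternating $r$-derivation $\Pi$ of $\OO_{F_0}$, such that $\Pi(h,f_2,\dots,f_r)\in(h)$ for every local equation $h$ of $H$;
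\item a nonzero rational $r$-form $\Omega$ such that, for every prime divisor $E$ over $F$, we have $\ord_E\Omega\geq-1$, and $\ord_E\Omega\geq0$ if $\ord_EH=0$.
\end{itemize}
Then $\divi\Omega=-\Delta$, the pair $(F,\Delta)$ is log canonical, and $F\setminus\Delta$ is canonical.
\end{lem}
\begin{proof}
Let $E\subset F$ be a prime divisor, with local equation $z$. Since $F\to F_0$ is finite, we can choose local functions $f_2,\dots,f_r$ on $F_0$ which restrict to a transcendence basis of $k(E)$. Then $dz,df_2,\dots,df_r$ is a basis of $\Omega_{F/k}$ at the generic point of $E$. By Seidenberg's theorem \cite{Sei}, the derivation $\partial=\Pi(-,f_2,\dots,f_r)$ preserves the normalisation. So $\Pi$ is regular along $E$. If $E\subset\Delta$, then $\partial h\in(h)$ gives $\partial z\in(z)$, so $\Pi$ vanishes along $E$.

The nonzero function $\langle\Pi,\Omega\rangle$ is therefore regular on $F$, hence constant. This forces $\divi\Omega=-\Delta$. The assumptions on $\Omega$ are now the required bounds on discrepancies.
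\end{proof}

For a pair as in the conclusion of the lemma, and in particular for $(\bU,\bD)$, the pair $(F,\Delta-\varepsilon H)$ is klt and log Fano for small $\varepsilon>0$. So a resolution of $F_{\bar k}$ is rationally connected \cite{Zha}. It has no regular one-forms, and its Picard group is finitely generated. Taking residues, we obtain:
\begin{equation}\label{e:units}
\text{over $\bar k$, the logarithmic one-forms are spanned by the $d\log u$, for $u$ a unit on $F\setminus\Delta$.}
\end{equation}

\subsection{Fundamental groups and torus actions}
Let $a(U)$ be the rank of $R^\times/\C^\times$. We call $U$ \emph{prepared} if $\hpi(U_\reg)\cong\widehat\Z^{a(U)}$ and $\pi_1(\bU_\reg)=1$.

\begin{prop}\label{p:prepared}
If $\hpi(U_\reg)\cong\widehat\Z^a$, then $a=a(U)$. Every variety of multiplicative type has a prepared quasi-\'etale cover.
\end{prop}
\begin{proof}
The first statement follows from the Kummer sequence, as the class group of $U$ is finitely generated.

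Every finite quotient of $\pi=\pi_1(U_\reg)$ acts faithfully on a rationally connected variety of dimension $2n$, namely the compactification of the corresponding cover. By the Jordan property \cite{PS,Bir}, it has an abelian subgroup of index at most some $J=J(n)$. Let $\pi'$ be the intersection of all subgroups of $\pi$ of index at most $J$. It has finite index, as $\pi$ is finitely generated. Its image in every finite quotient of $\pi$ is abelian, so its profinite completion is abelian. After passing to a cover, we may thus assume that $\hpi(U_\reg)\cong\widehat\Z^a$. This property persists on further covers. Finally, the smooth locus of a klt log Fano pair has finite fundamental group \cite{Bra}, and we pass to the universal cover of $\bU_\reg$.
\end{proof}

Let $T$ be the identity component of the group of automorphisms of $\bU$ preserving the divisor $H$. Choose a basis $u_1,\dots,u_a$ of $R^\times/\C^\times$, and set $\mu=(u_1,\dots,u_a):U\to(\C^\times)^a$.

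\begin{prop}\label{p:torus}
The group $T$ is a torus of dimension $a(U)$ preserving $\omega$, and $\mu$ is a dominant moment map. For general $t$, all points of $\mu^{-1}(t)$ have finite stabilisers and closed orbits.
\end{prop}
\begin{proof}
Since $H$ is ample, $T$ is a linear algebraic group. Its Lie algebra consists of the logarithmic vector fields. Contraction with $\omega$ identifies it with the space of logarithmic one-forms, which has basis $d\log u_j$ by \eqref{e:units}. These forms are closed, so $T$ preserves $\omega$. For $\xi,\xi'\in\operatorname{Lie}T$ the function $\omega(\xi,\xi')$ is regular on $\bU$, hence constant, so $[\xi,\xi']=0$. A subgroup $\mathbb G_a\subset T$ would give an open subset of $U$ of the form $\mathbb A^1\times V$, which has no nonzero logarithmic form of top degree. Hence $T$ is a torus. It acts generically freely, so the $d\log u_j$ are generically independent and $\mu$ is dominant.

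Take an equivariant projective resolution of $U$. Above any point fixed by a nontrivial one-parameter subgroup there is a fixed point, where a nonzero combination of the $d\log u_j$ vanishes. So no such point lies over a regular value $t$ of $\mu$ on the resolution. If a point over $t$ had a non-closed orbit, it would have a limit under a nontrivial one-parameter subgroup. This subgroup would fix all units, so the limit would be a fixed point over $t$.
\end{proof}

\subsection{Models}
We shall also need a compactification with milder singularities.

\begin{lem}\label{l:model}
There is a projective birational morphism $X\to\bU$, with $D$ the reduced preimage of $\bD$, such that:
\begin{itemize}
\item $(X,D)$ is $\Q$-factorial and dlt, and $\divi_X(\omega^n)=-D$;
\item $X\setminus D$ is terminal, and $X$ is smooth in codimension two;
\item every component of $D$ contains a \emph{corner}, that is, a smooth point of $X$ at which $2n$ components of $D$ meet transversally.
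\end{itemize}
\end{lem}
\begin{proof}
By \cite[Corollary 1.4.3]{BCHM}, we can extract exactly the divisors of non-positive discrepancy for the klt pair $(\bU,\bD-\varepsilon H)$, obtaining a $\Q$-factorial terminal variety. The discrepancies of $(\bU,\bD)$ are integers. So each extracted divisor either lies over $\bD$ and is a pole of $\omega^n$, or is a crepant divisor over $U$. Now take a $\Q$-factorial dlt modification \cite[Theorem 1.34]{Kol}; this does not change the complement of the boundary.

At a point of codimension two lying on $D$, a dlt pair has either simple normal crossings or a cyclic quotient singularity whose order is the index of $K_X+D$ \cite[\S3.3]{Kol}. This index is one. Condition (c) gives a zero-dimensional stratum of $D$. All minimal strata have the same dimension by \cite[Theorem 4.40]{Kol}, which gives the last property.
\end{proof}

We call $X$ a \emph{model} of $U$, and set $\cT=T_X(-\log D)$. The form $\omega$ gives an isomorphism $\cT\cong\cT^*$. If $\pi_1(\bU_\reg)=1$, then also $\pi_1(X_\reg)=1$.

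\section{The logarithmic tangent sheaf}\label{s:tangent}

In this section we study the subsheaves of degree zero of $\cT$. Degrees and stability are taken with respect to a fixed ample divisor on $X$.

\subsection{Semistability and corners}
We use the following theorem of Campana and P\u{a}un \cite{CP}. If $(Y,E)$ is a projective simple normal crossing pair with $K_Y+E$ pseudo-effective, then every torsion-free quotient of $\Omega_Y^1(\log E)^{\otimes m}$ has pseudo-effective determinant.

We apply this to a log resolution of a projective log canonical pair with reduced boundary and trivial log canonical class. It shows that the tensor powers of the logarithmic tangent sheaf of the pair are semistable of degree zero. This holds in particular on $X$ and on $\bU$. Recall that a nonzero section of a semistable sheaf of degree zero does not vanish along any divisor.

Call a sheaf on $X$ \emph{admissible} if it is the double dual of $\cE_1/\cE_2$, where $\cE_2\subset\cE_1$ are saturated subsheaves of degree zero in a direct sum of tensor powers of $\cT$. Admissible sheaves are semistable of degree zero, and are closed under duals and tensor products.

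\begin{lem}\label{l:corner}
Let $p$ be a corner.
\begin{itemize}
\item[(i)] A section of a tensor power of $\cT$ which vanishes at $p$ is zero.
\item[(ii)] Suppose $\pi_1(X_\reg)=1$. Then every admissible sheaf has trivial determinant and is locally free at $p$, and its nonzero sections do not vanish at $p$. Moreover, every saturated subsheaf of degree zero in $\cT$ is closed under the Lie bracket.
\end{itemize}
\end{lem}
\begin{proof}
The blow-up of $p$, with the reduced preimage of $D$, is a log canonical pair with trivial log canonical class. Its logarithmic tangent sheaf is the pullback of $\cT$. A section vanishing at $p$ vanishes there along a divisor. This proves (i).

Let $\cE_1$ be as above. The class $-c_1(\cE_1)$ is pseudo-effective of degree zero, so it is numerically trivial. It is then torsion, as $X$ is rationally connected, and trivial, as $\pi_1(X_\reg)=1$. By (i), the Pl\"ucker section of $\cE_1$ does not vanish at $p$, so $\cE_1$ is a subbundle near $p$. The same holds for $\cE_2$. The pullback of $\cE_1/\cE_2$ to the blow-up is thus semistable of degree zero, and the argument for (i) applies to it.

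Finally, let $\cG\subset\cT$ be saturated of degree zero. A generator of $\det(\cT/\cG)^*$ is a logarithmic form with kernel $\cG$. This form is closed, so $\cG$ is involutive.
\end{proof}

\begin{coro}\label{c:weight}
Let $\eta$ be a logarithmic $q$-form on $U$, and let $V\subset U_\reg$ be a smooth locally closed subvariety with $\eta|_V\neq0$. Then $[\eta|_V]\notin W_{2q-1}H^q(V)$.
\end{coro}
\begin{proof}
A logarithmic $q$-form whose class lies in $W_{2q-1}$ has no $q$-fold residues. It vanishes at a corner, so it is zero. Hence, on a resolution of $U$, the space $F^qH^q$ equals the summand $I^{q,q}$ of the Deligne splitting. This splitting is functorial. So $[\eta|_V]$ lies in $I^{q,q}$, and it is nonzero because $\eta|_V$ is a nonzero logarithmic form.
\end{proof}

\subsection{Holonomy}
Let $\cQ$ be a stable reflexive sheaf of degree zero on $X$. Balaji and Koll\'ar \cite{BK} attach to it a reductive group $\Hol(\cQ)$, acting irreducibly on a general fibre $Q$. The structure group of $\cQ$ reduces to $\Hol(\cQ)$ outside a subset of codimension two. Sections and direct summands of the tensor sheaves of $\cQ$ correspond to invariant vectors and subspaces. The component group is a quotient of $\pi_1(X_\reg)$.

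For a Lie subalgebra $\mathfrak h\subset\mathfrak{gl}(Q)$, let
\[
\delta:Q^*\otimes\mathfrak h\longrightarrow\wedge^2Q^*\otimes Q
\]
be the skew-symmetrisation. We use the classification of Cartan and Kobayashi--Nagano \cite{KN}. If $\mathfrak h$ acts irreducibly and $\ker\delta\neq0$, then $\mathfrak h$ is one of $\mathfrak{gl},\mathfrak{sl},\mathfrak{csp},\mathfrak{sp}$, or the complexified isotropy algebra of an irreducible Hermitian symmetric space. Only $\mathfrak{sl}$ and $\mathfrak{sp}$ do not contain the scalars.

\begin{prop}\label{p:hol}
Suppose $\pi_1(X_\reg)=1$, and let $\cG\subset\cT$ be a saturated stable subsheaf of degree zero and rank $r\geq2$. Then $\Hol(\cG)$ is $\SL_r$ or $\Sp_r$.
\end{prop}
\begin{proof}
Set $\cK=\cG^\perp$ and $\cQ=(\cT/\cK)^{**}\cong\cG^*$. By Lemma \ref{l:corner}, $\Hol(\cQ)$ is a connected subgroup of $\SL(Q)$. Let $\mathfrak h$ be its Lie algebra. We assume that $\delta$ is injective and derive a contradiction.

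We work on the open set where $(X,D)$ has simple normal crossings and $\cK$ is a subbundle. It contains the corners, and its complement has codimension at least two. The reduction of the structure group extends over this set, since $\GL(Q)/\Hol(\cQ)$ is affine. Let $p$ be a corner, with coordinates $x_i$ defining $D$. Using the frame $x_i\partial_{x_i}$, one sees that for local sections $\xi,\eta$ of $\cT$ and a local function $f$,
\begin{equation}\label{e:corner}
(\xi f)(p)=0,\qquad [\xi,\eta](p)=0\ \text{ in the fibre of $\cT$ at $p$}.
\end{equation}

As $\cK$ is involutive, $\cQ$ has the Bott connection $\nabla_\xi\bar\eta=\overline{[\xi,\eta]}$, defined for $\xi\in\cK$. By \eqref{e:corner}, its matrix in any local frame vanishes at $p$. If $s$ is a global section of a tensor sheaf $\cE$ of $\cQ$, then $\nabla s$ is a section of the admissible sheaf $\cK^*\otimes\cE$ which vanishes at $p$. So $\nabla s=0$. A reductive group is the stabiliser of its invariant tensors. Hence the Bott connection preserves the reduction.

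Locally, we extend it to a connection along all of $\cT$ preserving the reduction, by taking its matrix in an adapted frame to be zero on a complement of $\cK$. The torsion
\[
\tau(\xi,\eta)=\nabla_\xi\bar\eta-\nabla_\eta\bar\xi-\overline{[\xi,\eta]}
\]
vanishes if $\xi\in\cK$, so it is a section of $\wedge^2\cQ^*\otimes\cQ$. Two extensions differ by a section $b$ of the bundle with fibre $Q^*\otimes\mathfrak h$, and their torsions differ by $\delta b$. Fix an invariant complement of the image of $\delta$. There is a unique extension whose torsion lies in this complement. By uniqueness, it is a global logarithmic connection $\nabla$ on $\cQ$.

Near $p$, both the matrix and the torsion of our local extension vanish at $p$, by \eqref{e:corner}. So the correction $b$ vanishes at $p$, and so does the matrix $\Gamma=\sum\Gamma_i\,d\log x_i$ of $\nabla$. The curvature $d\Gamma+\Gamma\wedge\Gamma$ is then a global section of an admissible sheaf vanishing at $p$. Hence $\nabla$ is flat.

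We claim that $\nabla$ has no poles near $p$. Let $e=\sum x_i\partial_{x_i}$. Since $\Gamma(p)=0$, the equation $e(g)=-(\sum\Gamma_i)g$ has a holomorphic solution with $g(p)=1$. In the new frame, $\sum\Gamma_i=0$. Flatness gives $e(\Gamma_j)=0$, so $\Gamma_j=\Gamma_j(p)=0$, as claimed.

Every component of $D$ contains a corner, so $\nabla$ has no poles at all. As $\pi_1(X_\reg)=1$, its flat sections trivialise $\cQ$. This contradicts stability.
\end{proof}

\begin{coro}\label{c:alg}
In the situation of Proposition \ref{p:hol}, the foliation defined by $\cG$ has algebraic leaves.
\end{coro}
\begin{proof}
A reflexive sheaf $\cE$ is called pseudo-effective if, for $A$ ample and every $c>0$, there are $i>cj>0$ with $H^0(\operatorname{Sym}^i\cE\otimes\OO(jA))\neq0$. By \cite[Theorem 1.1]{HP}, on a projective klt variety which is smooth in codimension two, a pseudo-effective sheaf of degree zero whose symmetric powers are all stable becomes a numerically flat bundle on a quasi-\'etale cover.

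All symmetric powers of $\cG^*$ are stable, by Proposition \ref{p:hol}. The variety $X$ has no nontrivial quasi-\'etale covers. Its resolutions are simply connected, so a numerically flat bundle on $X$ has a nonzero section. Hence $\cG^*$ is not pseudo-effective. If $\mathcal F$ is the saturation of $\cG$ in $T_X$, then $\mathcal F^*\subset\cG^*$ is not pseudo-effective either. By \cite[Proposition 8.4]{Dru}, a foliation whose dual is not pseudo-effective has algebraic leaves.
\end{proof}

\section{Algebraic leaves}\label{s:leaves}

We now show that the leaves just found are themselves affine logarithmic Calabi--Yau varieties, and that their units are detected by global sections.

\subsection{The generic leaf}
Let $\cG$ be a saturated subsheaf of rank $r$ of $T_{\bU}(-\log\bD)$, with trivial determinant, defining a foliation with algebraic leaves. A subsheaf of $\cT$ with these properties induces one on $\bU$, which we denote by the same letter.

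Let $k\subset K$ be the field of first integrals. It is algebraically closed in $K$, and $K/k$ has transcendence degree $r$. Let $F_0$ be the closure of the image of $\Spec K\to\bU\times\Spec k$. Let $F$ be its normalisation, and $\Delta$ the reduced preimage of $\bD$. Thus $\OO(F\setminus\Delta)$ is the normalisation of the subring $kR\subset K$. We shall often use the following fact, valid on any normal birational model of $U$:
\begin{equation}\label{e:horiz}
\text{if $\cG$ is not tangent to a prime divisor $E$, then $\ord_E$ is trivial on $k$.}
\end{equation}

We call $\cG$ a \emph{symplectic summand} if the logarithmic tangent sheaf is $\cG\oplus\cG^\perp$. In that case $\omega=\omega'+\omega''$, for logarithmic forms $\omega',\omega''$ with kernels $\cG^\perp$ and $\cG$ respectively.

\begin{lem}\label{l:leaf}
\begin{itemize}
\item[(i)] The pair $(F,\Delta)$ is log canonical, $K_F+\Delta\sim0$, and $F\setminus\Delta$ is canonical. Logarithmic forms on $U$ restrict to logarithmic forms on $F$.
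\item[(ii)] If $\cG$ is nonzero and isotropic, then $F$ has a nonzero logarithmic one-form.
\item[(iii)] If $\cG$ is a symplectic summand, then $\omega'$ is nondegenerate on $T_F(-\log\Delta)$. Every derivation of $k$ extends uniquely to a rational section of $\cG^\perp$, and this extension preserves $\OO_F$ and the ideal of $\Delta$.
\end{itemize}
\end{lem}
\begin{proof}
A prime divisor $E$ over $F$ is a prime divisor over $\bU$ whose valuation is trivial on $k$. Let $\OO_E$ be its valuation ring. We have an exact sequence
\begin{equation}\label{e:der}
0\to\Der_k(\OO_E)\to\Der_\C(\OO_E)\to\OO_E\otimes_k\Der_\C(k)\to0,
\end{equation}
where we take logarithmic derivations if $\ord_EH>0$. By Section \ref{ss:log}, logarithmic forms on $U$ take values in $\OO_E$ on the middle term. This gives the last assertion of (i).

A generator $\Pi$ of $\det\cG$ is a $k$-linear logarithmic $r$-derivation. So it induces an $r$-derivation of $\OO_{F_0}$ as in Lemma \ref{l:crit}. Write $\omega^n=\Omega\wedge\theta$, where $\theta$ is a nonzero form of top degree of the field $k$. Then $\ord_E\Omega=\ord_E\omega^n$ for all $E$ as above. Lemma \ref{l:crit} now proves (i).

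For (ii), let $\partial\in\Der_\C(k)$, and lift it to a derivation $\tilde\partial$ of $K$. As $\cG$ is isotropic, the restriction of $\iota_{\tilde\partial}\omega$ to $F$ does not depend on the lift. It is logarithmic by \eqref{e:der}. It is nonzero for some $\partial$, since $\omega$ is nondegenerate.

For (iii), the top power of $\omega'|_F$ is a nonzero logarithmic form, hence a constant multiple of $\Omega$. So $\omega'$ is nondegenerate on the first term of \eqref{e:der}, for every prime divisor $E\subset F$. Taking the $\omega'$-orthogonal complement of that term splits the sequence, and the complement lies in $\cG^\perp$. As $F$ is normal, this proves (iii).
\end{proof}

\begin{coro}\label{c:factor}
Suppose $U=V\times V'$, and that the foliation by copies of $V$ has trivial determinant in $T_{\bU}(-\log\bD)$. Let $\eta$ be a logarithmic two-form on $U$ which is pulled back from a symplectic form on $V_\reg$. Then $(V,\eta)$ is of multiplicative type.
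\end{coro}
\begin{proof}
Specialise Lemma \ref{l:leaf}(i) to a general leaf. This shows that $V$ is a symplectic variety satisfying (a) and (b). Condition (c) follows from Corollary \ref{c:weight}.
\end{proof}

\subsection{Units on the leaves}

\begin{lem}\label{l:dlog}
Let $Z$ be either $X$ or $\bU$, and suppose $\pi_1(Z_\reg)=1$. Let $\cG$ be a subsheaf as above of the logarithmic tangent sheaf of $Z$. Let $y$ be a unit on $(F\setminus\Delta)_{\bar k}$. If $Z=\bU$, we also allow $y$ to be a unit on a quasi-\'etale cover of this variety. Then $d\log y|_\cG$ is a global section of $\cG^*$ on $Z$.
\end{lem}
\begin{proof}
Let $K'$ be the Galois closure of $K(y)/K$, and $\rho:Z'\to Z$ the normalisation in $K'$. We first check that $\beta=d\log y|_\cG$ is a regular section of $\rho^*\cG^*$ above each prime divisor $E\subset Z$.

If $E$ lies in the boundary, or if $\cG$ is tangent to $E$, then local sections $\xi$ of $\cG$ are logarithmic along $E$. They lift to logarithmic derivations on $Z'$, so $\xi(y)/y$ is regular. Otherwise, $\OO_E$ contains $kR$ by \eqref{e:horiz}, so $y$ is a unit above $E$. Moreover, $\rho$ is unramified over $E$. Indeed, extensions of $k$ are unramified there, and if $Z=\bU$ then $E$ defines a prime divisor on $F\setminus\Delta$. Again $\beta$ is regular.

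The sheaf $\rho^*\cG^*$ is semistable of degree zero. If $g$ belongs to the inertia group of a prime divisor of $Z'$, then $g\beta-\beta$ vanishes along that divisor, so $g\beta=\beta$. Since $\pi_1(Z_\reg)=1$, these inertia groups generate the Galois group. Hence $\beta$ descends to $Z$.
\end{proof}

\begin{thm}\label{t:stable}
Suppose $\pi_1(X_\reg)=1$, and let $\cG\subset\cT$ be a saturated stable subsheaf of degree zero. Then one of the following holds:
\begin{itemize}
\item $\cG\cong\OO_X$;
\item $\cG$ is a symplectic summand whose holonomy is the full symplectic group. It has algebraic leaves, and its generic leaf has no nonzero logarithmic one-forms or vector fields.
\end{itemize}
\end{thm}
\begin{proof}
In rank one, $\cG$ is trivial by Lemma \ref{l:corner}. Otherwise it has algebraic leaves, by Corollary \ref{c:alg}. As $\cG^*$ has no sections, Lemma \ref{l:dlog} and \eqref{e:units} show that $F$ has no logarithmic one-forms. By Lemma \ref{l:leaf}(ii), $\cG$ is not isotropic. The nonzero map $\cG\to\cG^*$ given by $\omega$ is an isomorphism, by stability. So $\cG$ is a symplectic summand. Proposition \ref{p:hol} gives its holonomy, and Lemma \ref{l:leaf}(iii) identifies logarithmic vector fields on $F$ with logarithmic one-forms.
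\end{proof}

\section{Decomposition}\label{s:decomp}

In this section we treat the two cases of Theorem \ref{t:stable} in turn, and then prove the results of the introduction.

\subsection{Splitting off a stable summand}

\begin{prop}\label{p:split}
Let $\cG\neq\cT$ be as in the second case of Theorem \ref{t:stable}. Then there is a quasi-\'etale cover $V_1\times V_2\to U$, where $V_1,V_2$ are of multiplicative type, $\dim V_1=\operatorname{rk}\cG$ and $a(V_1)=0$. The pullback of $\omega$ is the sum of their symplectic forms. The corresponding field extension is unramified along all prime divisors of $X\setminus D$.
\end{prop}
\begin{proof}
\emph{Step 1: a birational product.} Spread out $(F,H)$ to a projective family over a smooth variety $B$ with function field $k$. After shrinking $B$, Lemma \ref{l:leaf}(iii) lifts vector fields on $B$ to vector fields on the family which preserve $H$. Their flows show that all fibres are isomorphic to one pair $(F_1,H_1)$. The scheme of such isomorphisms is of finite type over $B$, since $H$ is ample. So $(F,H)$ and $(F_1,H_1)$ become isomorphic over $\bar k$.

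There are no logarithmic vector fields on $F$, so $\operatorname{Aut}(F_1,H_1)$ is finite. A component of the torsor of isomorphisms gives a Galois extension $K_2/k$, with group $\Lambda\subset\operatorname{Aut}(F_1,H_1)$, over which the family is constant. Set
\[
V_1=F_1\setminus H_1,\qquad R_1=\OO(V_1),\qquad K_1=\C(V_1).
\]
Then $K'=K\otimes_kK_2$ is the fraction field of $K_1\otimes_\C K_2$. The group $\Lambda=\operatorname{Gal}(K'/K)$ acts faithfully on both $K_1$ and $K_2$. The connection $\cG^\perp$ and the product connection differ by logarithmic vector fields along the fibres, so they agree. Thus the fields of first integrals of $\cG$ and $\cG^\perp$ in $K'$ are $K_2$ and $K_1$, respectively.

\emph{Step 2: ramification.} Let $E$ be a prime divisor of $X\setminus D$, and $v$ an extension of $\ord_E$ to $K'$. The sheaves $\cG$ and $\cG^\perp$ span the tangent space at a general point of $E$, so one of them is not tangent to $E$. By \eqref{e:horiz}, $v$ is trivial on $K_1^\Lambda$ or on $K_2^\Lambda$, hence on $K_1$ or on $K_2$. That field embeds in the residue field of $v$, so the inertia group acts trivially on it. Hence the inertia group is trivial. In particular, the normalisation $U'=\Spec R'$ of $U$ in $K'$ is a quasi-\'etale cover.

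\emph{Step 3: a biregular product.} Let $A_1$ and $A_2$ be the normalisations of the subrings $K_2R'$ and $K_1R'$ of $K'$. By Step 2, the valuation ring of each prime divisor of $U'$ contains $A_1$ or $A_2$. Hence $R'=A_1\cap A_2$.

By Step 1, $A_1=R_1\otimes K_2$. In particular, $K_1R'$ lies in the normal ring $K_1\otimes K_2$, and so does $A_2$. Now apply Lemma \ref{l:leaf}(iii) to the symplectic summand $\cG^\perp$ on the compactification of $U'$; it has algebraic leaves by Step 1. We find that $A_2$ is stable under $\Der_\C(K_1)\otimes1$. A $K_1$-subspace of $K_1\otimes K_2$ with this property has the form $K_1\otimes R_2$, for a subspace $R_2\subset K_2$. To see this, fix a basis of $K_2$ over $\C$, and differentiate the elements of minimal support, scaled to have one coordinate equal to $1$. Therefore
\[
R'=(R_1\otimes K_2)\cap(K_1\otimes R_2)=R_1\otimes R_2.
\]

So $U'=V_1\times V_2$, with $V_2=\Spec R_2$. The closed forms $\omega'$ and $\omega''$ descend to the factors, which are of multiplicative type by Corollary \ref{c:factor}. Finally, $a(V_1)=0$ because $F_1$ has no logarithmic one-forms.
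\end{proof}

\subsection{Torus factors and reductions}
We keep the notation $T,\mu$ of Proposition \ref{p:torus}.

\begin{prop}\label{p:torusfactor}
Suppose two units on $U$ do not Poisson commute. Then there is a finite \'etale cover $(\C^\times)^2\times V\to U$, with $(V,\omega_V)$ of multiplicative type. The pullback of $\omega$ differs from $\omega_V$ by a linear combination of forms $d\log u\wedge d\log u'$.
\end{prop}
\begin{proof}
The constant skew form induced by $\omega$ on $\operatorname{Lie}T$ is nonzero. Choose a two-dimensional subtorus $S$ on whose Lie algebra it is nondegenerate. No nonzero element of $\operatorname{Lie}S$ kills all units. So there are units $u_1,u_2$ on which $S$ acts by independent characters. If $V$ is a component of $\{u_1=u_2=1\}$, the action map $S\times V\to U$ is finite and \'etale.

Let $\sigma_1,\sigma_2$ be a basis of invariant one-forms on $S$. Since $\omega$ is $S$-invariant and logarithmic, its pullback can be written as
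\[
c\,(\sigma_1+\beta_1)\wedge(\sigma_2+\beta_2)+\omega_V,\qquad c\in\C^\times,
\]
where $\beta_1,\beta_2,\omega_V$ are logarithmic forms on $V$. It follows that $\omega_V$ is symplectic. Now apply Corollary \ref{c:factor} to the foliation $\ker\sigma_1\cap\ker\sigma_2$, and apply \eqref{e:units} to the $\beta_i$.
\end{proof}

\begin{prop}\label{p:reduction}
Suppose $U$ is prepared and all its units Poisson commute, so that $\mu$ is $T$-invariant. Let $M$ be a component of $\mu^{-1}(t)$, for general $t$, and let $Y=M/T$. Then $Y$ is of multiplicative type and $\hpi(Y_\reg)$ is finite.
\end{prop}
\begin{proof}
The variety $M$ is normal, and $T$ acts on it with finite stabilisers. So $Y$ is normal and affine, and $M\to Y$ is equidimensional. We may assume $\dim Y=2l>0$. The form $\omega|_M$ descends to a rational form $\omega_Y$. It is inverse to the Poisson structure which $\OO(Y)$ inherits from $R^T$.

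Every divisorial valuation over $Y$ extends to one over $M$, centred on $M$ if the first is centred on $Y$. A form is logarithmic, or regular, along a divisorial valuation if its pullback is so along such an extension. Hence $\omega_Y$ is regular on a resolution of $Y$ and logarithmic at infinity. In particular, $Y$ is a symplectic variety.

Put $R_m=H^0(\bU,mH)^T$. The Poisson bivector is logarithmic, so $\{R_m,R_{m'}\}\subset R_{m+m'}$. Replacing $H$ by a multiple, we may assume that $\bigoplus R_mz^m$ is generated in degree one. Let $F_0$ be the $\Proj$ of its image in $\OO(Y)[z]$. This is a Poisson compactification of $Y$, and $z=0$ is an ample Cartier divisor with Poisson ideal. Apply Lemma \ref{l:crit} to the top power of the Poisson bivector and to $\omega_Y^l$. This gives (a) and (b). The pullback of $\omega_Y^l$ is $\omega^l|_M$, so (c) follows from Corollary \ref{c:weight}.

For the fundamental group, we may replace $Y$ by the geometric generic reduction. On $\bU$, let $\cR=\operatorname{Lie}T\otimes\OO$, a subsheaf of the logarithmic tangent sheaf. Let $\cK=\cR^\perp\supset\cR$; this is the foliation by the fibres of $\mu$. Suppose that $\hpi(Y_\reg)$ is infinite. By Proposition \ref{p:prepared}, a quasi-\'etale cover of $Y$ has a nonconstant unit $y$. Lemma \ref{l:dlog}, applied to $\cK$, shows that $d\log y$ is a global section of $(\cK/\cR)^*$. In particular it descends to $Y$, so $a(Y)>0$.

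By the same lemma, the units of $Y$ span a trivial subsheaf of rank $a(Y)$ in $(\cK/\cR)^*\cong\cK/\cR$. Let $\cE\subset\cK$ be its preimage, which has trivial determinant. The leaves of $\cE$ are the preimages in $M$ of the orbits of the torus which Proposition \ref{p:torus} attaches to $Y$. A general such orbit is closed, and its preimage is a $T$-torsor over it. So the geometric generic leaf of $\cE$ is a torus, closed in $U$. By Lemma \ref{l:dlog}, its characters give sections which generate $\cE^*$ generically. Since $\det\cE$ is trivial, so is $\cE$. This gives $a(U)+a(Y)$ independent logarithmic vector fields on $\bU$, contradicting Proposition \ref{p:torus}.
\end{proof}

\subsection{Proof of Theorems \ref{t:sc} and \ref{t:main}}
We prove Theorem \ref{t:main} by induction on $\dim U$. We may assume that $U$ is prepared and is not a point. Choose a model $X$, so that $\pi_1(X_\reg)=1$.

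If two units do not Poisson commute, we apply Proposition \ref{p:torusfactor}, and then the induction hypothesis to $V$.

Next, suppose that $\cT$ has a subsheaf $\cG$ as in the second case of Theorem \ref{t:stable}. If $\cG=\cT$, the logarithmic forms correspond to the invariants of $\Sp_{2n}$ in the exterior algebra, so they are generated by $\omega$. Then $a(U)=0$, so $\hpi(U_\reg)=1$, and $U$ is irreducible symplectic. If $\cG\neq\cT$, take the cover $V_1\times V_2$ of Proposition \ref{p:split}. The group $\hpi(V_{1,\reg})$ is a direct factor of an open subgroup of $\widehat\Z^{a(U)}$, so it is free abelian. As $a(V_1)=0$, it is trivial by Proposition \ref{p:prepared}. Thus $V_1$ has no nontrivial covers and no nonconstant units. By induction, it is a product of irreducible symplectic varieties. We conclude by applying the induction hypothesis to $V_2$.

In the remaining case, the units commute and every saturated stable subsheaf of degree zero of $\cT$ is trivial. There is at least one such subsheaf, since $\cT$ is semistable. So $a(U)\geq1$. We take $U_0=U$. By Proposition \ref{p:reduction}, its general reductions have quasi-\'etale covers whose smooth loci have trivial $\hpi$. By induction, these covers are products of irreducible symplectic varieties. This proves Theorem \ref{t:main}.

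Now suppose $\hpi(U_\reg)=1$. Then $U$ has no nontrivial quasi-\'etale covers and no nonconstant units, so Theorem \ref{t:main} gives the decomposition of Theorem \ref{t:sc}(i). Each factor $U_i$ is prepared. On a model of it, a stable subsheaf of degree zero of the logarithmic tangent sheaf is a symplectic summand, by Theorem \ref{t:stable}. It defines a logarithmic two-form, so it is the whole sheaf. The holonomy is therefore the full symplectic group, which proves (ii). Finally, the logarithmic two-forms on $U$ are the linear combinations of the $\omega_i$. The $\omega_i$ are, up to scalars, the nonzero ones with maximal kernel. Their kernels determine the projections to the factors, which proves uniqueness. \qed

\subsection{Proof of Corollary \ref{c:res}}
Any two terminal crepant projective modifications of $U$ are isomorphic in codimension one, so their smooth loci have the same fundamental group. We prove the conclusion whenever this group is trivial, by induction on the dimension.

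For a model $X$, both $(X\setminus D)_\reg$ and $X_\reg$ are then simply connected, and $a(U)=0$. So a stable subsheaf $\cG\subset\cT$ of degree zero is in the second case of Theorem \ref{t:stable}. If $\cG=\cT$, we are done. Otherwise, the cover of Proposition \ref{p:split} is trivial, being \'etale over $(X\setminus D)_\reg$. Hence $U=V_1\times V_2$. A product of terminal crepant modifications of $V_1$ and $V_2$ is such a modification of $U$. So both factors satisfy the hypothesis, and we conclude by induction. \qed

\subsection{Proof of Corollary \ref{c:char}}\label{ss:char}
Let $U$ be a component of the normalised character variety. By \cite[Theorem 5.3]{Su}, it is a symplectic variety. The first main theorem of \cite{Su}, in its strong form, gives a normal projective Poisson compactification whose boundary is Poisson and supports an effective ample Cartier divisor. The resulting pair is log canonical, with trivial log canonical class. So the Poisson bivector is logarithmic, and its top power is a nonzero section of a trivial line bundle. This gives (a) and (b).

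For (c), let $N=G^{2g}\times\prod\mathcal C_i$, and let $\Phi:N\to G$ be given by the surface relation. There is an algebraic two-form $\varpi$ on $N$ with $d\varpi=\Phi^*\chi$, for a bi-invariant three-form $\chi$ on $G$. Its restriction to $\Phi^{-1}(1)$ is the pullback of $\omega$ \cite{AMM,Boa}. The pair $(\chi,\varpi)$ defines a class in the relative cohomology $H^3(\Phi)$. This mixed Hodge structure is of Hodge--Tate type, because so is the cohomology of $G$ and of each $\mathcal C_i$.

Choose a smooth locally closed subvariety $V\subset\Phi^{-1}(1)$ with a dominant quotient map to $U_\reg$. The class of the pullback of $\omega$ lies in the image of $H^3(\Phi)\to H^2(V)$. Hence the class of the pullback of $\omega^n$ lies in a Hodge--Tate substructure of $H^{2n}(V)$. It is a nonzero element of $F^{2n}$, being the class of a nonzero logarithmic form. So it does not lie in $W_{4n-1}$. Therefore the class of $\omega^n$ on $U_\reg$ does not lie in $W_{4n-1}$ either. \qed

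\section{Open questions and future directions}\label{s:fut}

Our results do not classify the irreducible factors, nor do they compute the factors of a given character variety.

\begin{ques}
For which groups and conjugacy classes is the character variety covered by a single irreducible symplectic variety?
\end{ques}

For quivers, one expects the answer to be governed by the set $\Sigma_{q,\theta}$ of \cite{ST}. We have not verified Definition \ref{d:mult} for all multiplicative quiver varieties, so we make no claim here about the refined decomposition conjectured in that paper.

Maximality of the boundary was needed in order to use corners in Proposition \ref{p:hol}. It excludes, for instance, the complement of a smooth plane cubic.

\begin{ques}
Does Theorem \ref{t:main} hold without condition (c)? Is there a version for affine logarithmic Calabi--Yau varieties which are not symplectic, with additional factors of holonomy $\SL$?
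\end{ques}

\end{document}
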